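# The triangular Abrikosov lattice is the exact ground state of the rotating Gross–Pitaevskii gas at weak coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for a fixed interval of chemical potentials, the triangular Abrikosov solution is the exact global minimizer of the two-dimensional rotating Gross–Pitaevskii energy. The competitors are arbitrary wave functions on arbitrary tori, and the interval does not depend on the number of vortices. We deduce a defect bound for minimizers in the plane, and crystallization of the vortices of large trapped condensates. The proof starts from the recently constructed sharp Gaussian Fourier certificate for the triangular lattice.

## 1. Introduction

The vortices of a rotating Bose–Einstein condensate are observed to form a triangular lattice. Deriving this from Gross–Pitaevskii (GP) theory is a long-standing problem, recorded as open by Correggi and Dimonte [CD, §1]. We solve it when the ratio of interaction energy to rotation frequency is below a fixed constant.

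### 1.1 Results

Identify $\mathbb R^2$ with $\mathbb C$. Write $z\wedge x=\operatorname{Im}(\bar zx)$, $\langle x\rangle=1+|x|$ and $Q_R=[-R/2,R/2]^2$. We use units in which the rotation creates one vortex per unit area. The GP energy density and equation are
$$e_\mu(\psi)=|D\psi|^2-\mu|\psi|^2+\tfrac12|\psi|^4,\qquad D=\nabla-i\pi x^\perp,$$
$$-D^2\psi+|\psi|^2\psi=\mu\psi .\tag{1}$$
Their symmetry group $G$ is generated by constant phases, rotations, and the magnetic translations
$$T_z\psi(x)=e^{i\pi z\wedge x}\psi(x-z).$$

Call $\psi$ *periodic* if there is a lattice $\Gamma$ such that $T_\lambda\psi=\xi_\lambda\psi$ for all $\lambda\in\Gamma$, with constants $|\xi_\lambda|=1$. These are the wave functions on magnetic tori. We write $\operatorname{Av}$ for the mean over a period cell.

The triangular lattice of covolume one is
$$\Lambda=a(\mathbb Z+e^{i\pi/3}\mathbb Z),\qquad a^2=2/\sqrt3 .$$
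The function $s(z)=|z|^2/a^2$ is integer-valued on $\Lambda$.

At $\mu=2\pi$ a branch of periodic solutions $\psi_\mu$ of (1) bifurcates from zero. The zero set of $\psi_\mu$ is $\Lambda$, and each zero is nondegenerate of degree one. This is the classical *triangular Abrikosov solution*, whose construction is recalled in §6. Put
$$e_\triangle(\mu)=\operatorname{Av}e_\mu(\psi_\mu),\qquad n(\mu)=\operatorname{Av}|\psi_\mu|^2,$$
with $\psi_\mu=0$ for $\mu\le2\pi$.

**Theorem 1 (exact crystallization).** *There is $\mu_0>2\pi$ such that, for every $\mu\in(2\pi,\mu_0)$ and every periodic $\psi\in H^1_{\rm loc}(\mathbb R^2)$,*
$$\operatorname{Av}e_\mu(\psi)\ge e_\triangle(\mu).$$
*Equality holds if and only if $\psi=g\psi_\mu$ for some $g\in G$.*

In particular, up to symmetry, $\psi_\mu$ is the unique minimizer among all periodic states of mean density $n(\mu)$.

For states that are not periodic, we measure the distance to a perfect lattice near $y$ by
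$$\operatorname{dist}_\mu(\psi;y)=\min_{g\in G}\ \sup_x\ \langle x-y\rangle^{-5}|\psi(x)-g\psi_\mu(x)| .$$
For the solutions considered below, elliptic estimates turn smallness of this quantity into $C^1$ closeness on any fixed ball about $y$. The vortices in that ball then have degree one and lie close to the sites of a triangular lattice, one at each site.

**Theorem 2 (the plane).** *Let $\mu\in(2\pi,\mu_0)$. There are $c,C>0$, depending only on $\mu$, such that every bounded solution of (1) on $\mathbb R^2$ satisfies*
$$\int_{Q_R}\big(e_\mu(\psi)-e_\triangle(\mu)\big)\ge c\int_{Q_R}\operatorname{dist}_\mu(\psi;y)^2\,dy-CR\qquad(R\ge1).$$
*If $\psi$ also minimizes the energy under compactly supported perturbations, then*
$$\int_{Q_R}\operatorname{dist}_\mu(\psi;y)^2\,dy\le CR .$$

Thus the defects of a minimizer occupy an area at most proportional to the perimeter of the square.

Now let $V$ be continuous, with $\min V=0$ and $V\to\infty$ at infinity. Fix $m>0$. Let $\Psi_\ell$ minimize
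$$\mathcal E_\ell[\psi]=\int|D\psi|^2+V(x/\ell)|\psi|^2+\tfrac12|\psi|^4\quad\text{subject to}\quad\int|\psi|^2=m\ell^2,$$
and let $\mu_\ell$ be its Lagrange multiplier. This includes harmonic traps. It also includes the anharmonic and annular traps of [CD], with $V(X)=|X|^\alpha-c|X|^2+\text{const}$, $\alpha>2$, and coupling constant $\varepsilon^{-2}=m\ell^2/4$.

**Theorem 3 (trapped condensates).** *The multipliers $\mu_\ell$ are bounded as $\ell\to\infty$. Take a subsequence with $\mu_\ell\to\bar\mu$, and put $\mu(X)=\bar\mu-V(X)$.*

*(a) If $2\pi<\mu(X)<\mu_0$ and $x_\ell/\ell\to X$, then*
$$\limsup_{\ell\to\infty}\int_{x_\ell+Q_R}\operatorname{dist}_{\mu(X)}(\Psi_\ell;y)^2\,dy\le C(X)R\qquad(R\ge1).$$
*If instead $\mu(X)\le2\pi$, then $|\Psi_\ell(x_\ell+\cdot)|\to0$ locally uniformly.*

*(b) There is $m_0(V)>0$ such that $\bar\mu<\mu_0$ whenever $m<m_0(V)$, so that (a) covers the whole condensate. In this case $\bar\mu$ is determined by $\int n(\bar\mu-V)=m$, and*
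$$|\Psi_\ell(\ell\,\cdot)|^2\rightharpoonup n(\bar\mu-V),\qquad \ell^{-2}\mathcal E_\ell[\Psi_\ell]\to\bar\mu m+\int e_\triangle(\bar\mu-V).$$

### 1.2 Previous results and what is new

Vortex lattices go back to Abrikosov [A] and to Kleiner, Roth and Autler [KRA]. In Ginzburg–Landau theory, see [TS, ST] and their references for bifurcation, comparison among lattices with one vortex per cell, and local stability.

Minimization over all configurations has been understood only in two limit models.

* **Point vortices.** Sandier and Serfaty [SS2] derived a Coulomb renormalized energy. Its minimization by the triangular lattice was obtained in 2026 by OpenAI [O2]. Muratov and Simon [MS] have announced uniqueness and rigidity.
* **The lowest Landau level (LLL).** This model describes the limit $\mu\downarrow2\pi$ [ABN, AS, NR]. Using the certificate of [O1], Di Fratta and Slastikov [DS] and Cheng [Ch] proved that the triangular lattice minimizes the LLL energy. The paper [DS] also identifies the resulting Thomas–Fermi limit. Cheng classifies equality on tori, proves stability on each fixed torus, and controls radial correlations uniformly in the torus.

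The LLL results determine the leading term of the GP energy as $\mu\downarrow2\pi$. They do not identify the bulk ground state at any fixed $\mu>2\pi$. On a torus of bounded shape with $N$ vortices, the LLL Hessian has a gap of order $N^{-2}$ [Ch], so direct perturbation theory gives an interval that shrinks as $N\to\infty$.

To my knowledge, Theorem 1 is the first exact identification of the bulk vortex ground state of the full GP functional. The same functional, at reduced field $2\pi/\mu$, gives the bulk energy of extreme type-II superconductors [SS1, AS]. That energy is therefore also determined exactly on an interval below the second critical field.

The proof has three new ingredients:

1. Rigidity among *all bounded* LLL functions, with no periodicity assumption (§3).
2. A quadratic stability estimate for the local distance to a lattice, uniform in the volume (§4).
3. A cancellation theorem: symmetric quasi-local perturbations of the energy are also quadratic in that distance (§5).

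The last step plays the role of the cancellation of linear terms in Theil's crystallization proof for particles [Th].

The constant $\mu_0$ comes from compactness and is not explicit. We do not treat $\mu\ge\mu_0$, which includes the small-core Thomas–Fermi regime discussed in [CD], or Ginzburg–Landau theory with an induced magnetic field.

### 1.3 Two cited inputs

**Input A (Gaussian certificate).** *There are a real radial Schwartz function $f$ and a constant $c>0$ such that $f=e^{-\pi|\cdot|^2}$ and $\hat f=0$ on $\Lambda\setminus\{0\}$, and*
$$\min\{e^{-\pi|z|^2}-f(z),\ \hat f(z)\}\ge c\,e^{-17\pi s(z)/50}\operatorname{dist}\big(s(z),\{1,2,3,\dots\}\big)^2 .$$

Here $\hat f(z)=\int f(x)e^{-2\pi ix\cdot z}dx$. The function is constructed in the preprint [O1], with computer assistance. The displayed lower bound is [Ch, Proposition 4.3]. It is derived there from the estimates of [O1, Proposition 5.1, Lemmas 4.1 and 6.1–6.3, proof of Proposition 6.4], which [Ch] collects as Hypothesis 4.2. We do not reprove this input, and we use no further computer assistance.

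**Input B (Fournais–Helffer [FH]).** *A bounded solution of (1) on $\mathbb R^2$ vanishes if $\mu\le2\pi$. If $2\pi<\mu\le2\pi+1$, it satisfies $\|\psi\|_\infty^2\le C(\mu-2\pi)$ with an absolute constant $C$.*

## 2. The lowest Landau level

### 2.1 Basic facts

The group $G$ is a four-dimensional Lie group, with Lie algebra $\mathfrak g$, and $T_zT_w=e^{i\pi z\wedge w}T_{z+w}$. Each $g\in G$ covers a rigid motion $x\mapsto g\cdot x$, with $|gu|(g\cdot x)=|u|(x)$.

Put $L=-D^2-2\pi\ge0$. The projection $\Pi$ onto its kernel has integral kernel $e^{i\pi y\wedge x}e^{-\pi|x-y|^2/2}$. Write
$$\|u\|_{(N)}=\sup_x\langle x\rangle^{-N}|u(x)| .$$
Let $\mathcal F_N$ be the space of $u$ such that $e^{\pi|x|^2/2}u$ is entire and $\|u\|_{(N)}<\infty$. Let $\mathcal F=\bigcup_N\mathcal F_N$.

For $u\in\mathcal F$ we have $\Pi u=u$ and the mean value bound $|u(x)|\le C\|u\|_{L^2(B_1(x))}$. Bounded sequences in $\mathcal F_N$ have locally uniformly convergent subsequences. Differentiating $u=\Pi u$ shows that $\mathfrak g$ maps $\mathcal F_N$ boundedly into $\mathcal F_{N+2}$. Hence, for $X\in\mathfrak g$ with $|X|\le1$,
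$$\|e^Xu-u\|_{(N+2)}\le C|X|\|u\|_{(N)},\qquad\|e^Xu-u-Xu\|_{(N+4)}\le C|X|^2\|u\|_{(N)} .\tag{2}$$

Let $v\in\mathcal F_0$ be the Weierstrass sigma function of $\Lambda$ times $e^{-\pi|x|^2/2}$, normalized by $\operatorname{Av}|v|^2=1$. Its zeros are simple and form $\Lambda$. Put $\beta=\operatorname{Av}|v|^4$.

The stabilizer $S\subset G$ of $v$ contains the maps
$$\gamma_\lambda=(-1)^{s(\lambda)}T_\lambda\quad(\lambda\in\Lambda),\qquad\gamma_*u(x)=e^{i\pi/3}u(e^{-i\pi/3}x),$$
and is generated by $\gamma_a$ and $\gamma_*$. An $S$-invariant element of $\mathcal F$ vanishes on $\Lambda$, so it is a multiple of $v$ by Liouville's theorem.

The orbit $\mathcal M=Gv$ is a compact four-dimensional manifold. Its tangent space $\mathcal T=\mathfrak gv\subset\mathcal F_2$ is $S$-invariant. Restriction to $B_1$ is injective on $\mathcal F$, so it embeds $\mathcal M$ in $L^2(B_1)$. Therefore, if $v_1,v_2\in\mathcal M$ and $\epsilon=\|v_1-v_2\|_{L^2(B_1)}$, then
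$$v_2=e^Xv_1\text{ with }|X|\le C\epsilon\ \text{ when $\epsilon$ is small},\qquad\|v_1-v_2\|_{(2)}\le C\epsilon\ \text{ always}.\tag{3}$$

### 2.2 The ambiguity distribution

We use the symplectic Fourier transform $\tilde\varphi(z)=\int e^{2\pi iz\wedge x}\varphi(x)\,dx$. It is an involution, and equals $\hat\varphi$ for radial $\varphi$.

For Schwartz functions $u,w\in\mathcal F$, put $A_{u,w}(z)=(u|T_zw)$, where $(u|w)=\int\bar uw$. For Schwartz $\varphi$,
$$\int\varphi A_{u,w}=\iint\bar u(x)w(y)\,e^{i\pi y\wedge x}\Big[\int\varphi(z)e^{i\pi z\wedge(x+y)}e^{-\pi|x-y-z|^2/2}dz\Big]dx\,dy .$$
The bracket decays rapidly in both $x-y$ and $x+y$. The formula therefore defines a tempered distribution $A_{u,w}$ for all $u,w\in\mathcal F$. It is continuous under locally uniform convergence of sequences bounded in $\mathcal F_N$.

**Lemma 4.** *For $u,w\in\mathcal F$ and $\lambda\in\mathbb C$,*
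$$\widetilde{\bar uw}=e^{-\pi|z|^2/2}A_{u,w},\tag{4}$$
$$A_{u,w}(z+\lambda)=e^{-i\pi\lambda\wedge z}A_{T_{-\lambda}u,w}(z)=e^{i\pi\lambda\wedge z}A_{u,T_\lambda w}(z).\tag{5}$$
*Moreover, with $A=A_{u,u}$, the tensor product*
$$J(b,p)=A(b/2+p)\,A(b/2-p)$$
*equals its own symplectic Fourier transform in the variable $p$.*

*Proof.* Approximating $u$ by $\Pi(1_{B_R}u)$, and likewise $w$, we may assume both are Schwartz. The reproducing formula gives $\Pi(e^{2\pi iz\wedge\cdot}w)=e^{-\pi|z|^2/2}T_zw$, which proves (4). The group law gives (5).

Moyal's identity [Fo, Chapter 1] states that, for square-integrable LLL functions,
$$\int(u_1|T_yu_2)(u_3|T_{-y}u_4)\,dy=(u_1|u_4)(u_3|u_2).$$
Take $u_1=T_{-z}u$, $u_3=T_{-z'}u$ and $u_2=u_4=u$. This gives
$$A(z)A(z')=\int e^{i\pi(z-z')\wedge y}A(z+y)A(z'-y)\,dy .$$
Substituting $z=b/2+p$ and $z'=b/2-p$ proves the last claim. ∎

Suppose $u\in\mathcal F_0$ and $|u|^2$ is invariant under some lattice. By (4), $A=\sum c_z\delta_z$, where $z$ runs over a lattice, $c_{-z}=\bar c_z$, and
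$$|u(x)|^2=\sum c_ze^{-\pi|z|^2/2}e^{2\pi ix\wedge z}.$$
Near $b=0$ we have $J=\delta_0(b)\otimes\nu(p)$ with $\nu=\sum|c_z|^2\delta_z$. By Lemma 4, the positive measure $\nu$ is tempered and
$$\tilde\nu=\nu .\tag{6}$$

### 2.3 The energy deficit

Define a real radial Schwartz function $K$ by
$$\tilde K(z)=e^{-\pi|z|^2}\,\frac{\sin\pi s(z)}{\pi s(z)} .$$
Convolution with $K$ sends any function that is invariant under a rotated copy of $\Lambda$ to its mean. Hence
$$\omega_u:=K*|u|^2-1$$
vanishes for $u\in\mathcal M$.

For bounded $\varphi$, put $\varphi^*(y)=\sup_x\langle x-y\rangle^{-2}|\varphi(x)|$. Then
$$\varphi^*(x)\le\langle x-y\rangle^2\varphi^*(y).\tag{7}$$
For periodic $u$, let $E_0(u)=\operatorname{Av}(\frac12|u|^4-\beta|u|^2)$.

**Lemma 5.** *There is $c>0$ such that $E_0(u)-E_0(v)\ge c\operatorname{Av}(\omega_u^*)^2$ for every periodic $u\in\mathcal F_0$.*

*Proof.* We begin with the linear programming argument of [DS, Ch]. Let $h=e^{-\pi|\cdot|^2}-f+\hat f$. By Parseval's identity and (6),
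$$\operatorname{Av}|u|^4=\int e^{-\pi|z|^2}d\nu=\int h\,d\nu .$$
Taking $u=v$ gives $h(0)=\beta$, since $h$ vanishes on $\Lambda\setminus\{0\}$. Thus
$$E_0(u)-E_0(v)=\tfrac\beta2(c_0-1)^2+\tfrac12\sum_{z\ne0}h(z)|c_z|^2 .$$
Input A gives $h\ge c\langle z\rangle^4\tilde K^2$. The right side therefore controls $\operatorname{Av}(|\omega_u|^2+|\nabla^2\omega_u|^2)$. By Sobolev's inequality it controls the mean of $x\mapsto\sup_{B_1(x)}\omega_u^2$. Finally,
$$\omega_u^*(y)^2\le C\int\langle x-y\rangle^{-4}\sup_{B_1(x)}\omega_u^2\,dx,$$
and we average over $y$. ∎

## 3. Rigidity

**Proposition 6.** *If $u\in\mathcal F_0$ and $\omega_u=0$, then $u\in\mathcal M$.*

For periodic $u$ this corresponds to the equality case in [Ch]. We need the general statement to exclude defects of zero energy.

*Proof.* By (4), the hypothesis says that $\frac{\sin\pi s}{\pi s}A=\delta_0$. Hence $A=\delta_0$ on $\{s<1\}$ and $e^{\pm2\pi is}A=A$. In particular, $s$ is integer-valued on $\Sigma=\operatorname{supp}A$.

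*Step 1: $\Sigma$ lies in a lattice.* We have $s(b/2+p)-s(b/2-p)=\sqrt3\,b\cdot p$. So $J$ is unchanged on multiplication by $e^{\pm2\pi i\sqrt3\,b\cdot p}$. Since $J$ is its own Fourier transform in $p$, it is also invariant under
$$(b,p)\mapsto(b,p\pm i\sqrt3\,b).$$
The support of $A\otimes A$ is $\Sigma\times\Sigma$. It follows that
$$z,z'\in\Sigma\quad\Longrightarrow\quad z\pm i\sqrt3(z+z')\in\Sigma .$$
Add and subtract the integer values of $s$ at these two points. The sum gives $6s(z+z')\in\mathbb Z$. Together with the difference, this yields
$$12\,z\cdot z'/a^2\in\mathbb Z,\qquad4\sqrt3\,z\wedge z'/a^2\in\mathbb Z .\tag{8}$$
Thus $12s$ is integer-valued on the group generated by $\Sigma$. That group is discrete, so it lies in a lattice.

Since $|u|^2$ is bounded, its Fourier transform contains no derivatives of Dirac masses at isolated points of its support. So $|u|^2$ is invariant under a lattice, and (6) applies, with $\nu(\{0\})=1$.

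*Step 2: $\nu(\{s=1\})=6$.* We use a classical argument of Hecke. For $\operatorname{Im}\tau>0$ put $\Theta(\tau)=\int e^{2\pi i\tau s}d\nu$. Integrality of $s$ and (6) give
$$\Theta(\tau+1)=\Theta(\tau),\qquad\Theta\big(-1/(3\tau)\big)=-i\sqrt3\,\tau\,\Theta(\tau).$$
By Poisson summation, $\Theta_\Lambda(\tau)=\sum_{\lambda\in\Lambda}e^{2\pi i\tau s(\lambda)}$ satisfies the same identities.

Let $\eta$ be Dedekind's function. The holomorphic function
$$\frac{\Theta(\tau)-\Theta_\Lambda(\tau)}{\eta(\tau)\eta(3\tau)}$$
has modulus invariant under both substitutions. It tends to zero as $\operatorname{Im}\tau\to\infty$: the numerator is $O(e^{-2\pi\operatorname{Im}\tau})$, while the denominator has size $e^{-\pi\operatorname{Im}\tau/3}$.

If $|\operatorname{Re}\tau|\le\frac12$ and $\operatorname{Im}\tau<\frac14$, the second substitution multiplies $\operatorname{Im}\tau$ by at least $16/15$. So every orbit meets $\{|\operatorname{Re}\tau|\le\frac12,\ \operatorname{Im}\tau\ge\frac14\}$, and the modulus attains its maximum. The maximum principle gives $\Theta=\Theta_\Lambda$, which proves the claim.

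*Step 3: identification.* Let $\phi$ be the angle between two points of $\Sigma\cap\{s=1\}$. By (8), $j=12\cos\phi$ and $k=4\sqrt3\sin\phi$ are integers with $j^2+3k^2=144$. This forces $k\in\{0,\pm6\}$, so $\phi\in\frac\pi3\mathbb Z$. After rotating $u$, we may assume that $\Sigma\cap\{s=1\}$ is contained in the set of six shortest vectors of $\Lambda$.

The measure $\nu$ is supported on a lattice and equals $\tilde\nu$. It is therefore periodic, and $\nu(\{z\})$ is the mean of $e^{2\pi iz\wedge p}d\nu(p)$ for each $z\in\Sigma$. Consequently $\nu(\{z\})\le\nu(\{0\})=1$, with equality only if $z\wedge\Sigma\subset\mathbb Z$. By Step 2, equality holds at all six shortest vectors. Since
$$\{p:\lambda\wedge p\in\mathbb Z\text{ for all }\lambda\in\Lambda\}=\Lambda,$$
we get $\Sigma\subset\Lambda$. So $|u|$ is $\Lambda$-invariant.

Integrating $\Delta\log|u|=2\pi(\sum_{\text{zeros}}\delta_p-1)$ over a cell shows that $u$ has exactly one zero per cell. After a magnetic translation, $u/v$ is entire with periodic modulus, hence constant. The constant has modulus one because $\operatorname{Av}|u|^2=c_0=1$. ∎

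Put $\mathcal V=\mathbb Rv+\mathcal T$.

**Proposition 7.** *Let $w\in\mathcal F$.*

*(a) If $K*\operatorname{Re}(\bar vw)=0$, then $w\in\mathcal T$.*

*(b) If $\gamma_*w=w$ and $\gamma_aw-w\in\mathcal T$, then $w\in\mathcal V$.*

*(c) If $\gamma_*w=w$ and $\|\gamma_aw-w-t\|_{(7)}\le\epsilon$ for some $t\in\mathcal T$, then $\|w-w_0\|_{(8)}\le C\epsilon$ for some $w_0\in\mathcal V$.*

*Proof.* Put $\Phi=A_{v,w}$ and $\Xi=A_{w,v}$, so that $\Xi(z)=\overline{\Phi(-z)}$. By (5), for $\lambda\in\Lambda$,
$$\Phi(z+\lambda)=(-1)^{s(\lambda)}e^{-i\pi\lambda\wedge z}\Phi(z),\qquad\Xi(z+\lambda)=(-1)^{s(\lambda)}e^{i\pi\lambda\wedge z}\Xi(z).\tag{9}$$
The $\Lambda$-translates of the disc $O=\{s<\frac12\}$ cover the plane. By (9) and (4), the restriction $\Phi|_O$ determines $w$.

If $\Phi|_O$ is supported at $0$, it equals $\tilde P$ for a polynomial $P$, which we call the *symbol* of $w$. Then $\Xi|_O$ is the transform of $\bar P$. The symbol of $v$ is $1$. For $\gamma\in S$ we have $(\bar v\,\gamma w)(x)=(\bar vw)(\gamma^{-1}\cdot x)$, so $\gamma w$ has symbol $P(\gamma^{-1}\cdot x)$.

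(a) The hypothesis is $\tilde K(\Phi+\Xi)=0$. Hence $\Xi=-\Phi$ on $O$. Translating by $\lambda\in\Lambda$ and using (9), we find
$$\sin\big(\pi s(z+\lambda)\big)\sin(\pi\lambda\wedge z)\,\Phi(z)=0\quad\text{on }O .\tag{10}$$
Given $z\in O\setminus\{0\}$, choose $\lambda$ with $\lambda\wedge z\notin\mathbb Z$. The numbers $s(z\pm\lambda)$ cannot both be integers, since their sum is $2s(z)+2s(\lambda)$ and $0<2s(z)<1$. So $\Phi$ vanishes near $z$. Thus $w$ has a symbol $P$, and $\bar P=-P$.

Near $0$, the factor in (10) is a nonvanishing smooth multiple of $(2z\cdot\lambda+|z|^2)(\lambda\wedge z)$. Adding the resulting equations for $\lambda$ and $-\lambda$ gives $\operatorname{Im}(\bar\lambda^2z^2)\tilde P=0$. Taking $\lambda=a$ and $\lambda=ae^{i\pi/3}$, we obtain
$$\partial_1\partial_2P=(\partial_1^2-\partial_2^2)P=0 .$$
Therefore $P\in i\mathcal P$, where $\mathcal P=\operatorname{span}_{\mathbb R}\{1,x_1,x_2,|x|^2\}$.

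The space of solutions $w$ thus has real dimension at most four. It contains $\mathcal T$, as one sees by differentiating $\omega_{gv}=0$. So it equals $\mathcal T$, and the symbols of elements of $\mathcal T$ are exactly the elements of $i\mathcal P$.

(b) The set of $\gamma\in S$ with $\gamma w-w\in\mathcal T$ is a subgroup, so it is all of $S$. Hence $(e^{2\pi iz\wedge\lambda}-1)\Phi$ vanishes on $O\setminus\{0\}$ for every $\lambda\in\Lambda$. It follows that $w$ has a symbol $P$, and that
$$P(\cdot-\lambda)-P\in i\mathcal P\qquad(\lambda\in\Lambda).$$
So $\operatorname{Re}P$ is constant and $\deg P\le3$. A polynomial of degree at most three that is invariant under rotation by $\pi/3$ is a combination of $1$ and $|x|^2$. Hence $P\in\mathbb R+i\mathcal P$, that is, $w\in\mathcal V$.

(c) Subtract from $w$ its real-orthogonal projection onto $\mathcal V$ in $L^2(B_3)$. This preserves the hypotheses, with a different $t$. Let $\kappa=\|w\|_{L^2(B_3)}$.

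Restricting the hypothesis to $B_1$, and using that $\mathcal T$ is finite-dimensional, gives $\|t\|_{(2)}\le C(\kappa+\epsilon)$. By rotation invariance, each of the six shortest vectors $\lambda\in\Lambda$ then satisfies
$$|w(x)|\le|w(x-\lambda)|+C(\kappa+\epsilon)\langle x\rangle^7 .$$
When $|x|\ge2$, one of them has $|x-\lambda|\le|x|-\frac12$. Also $|w|\le C\kappa$ on $B_2$. Iterating gives $\|w\|_{(8)}\le C(\kappa+\epsilon)$.

It remains to show $\kappa\le C\epsilon$. Otherwise there is a sequence with $\kappa=1$ and $\epsilon\to0$. A subsequence converges locally uniformly to a nonzero function that is orthogonal to $\mathcal V$ and satisfies the hypotheses of (b). This is a contradiction. ∎

## 4. Stability, uniformly in the volume

For $u\in\mathcal F_0$ put
$$d_u(y)=\min_{v'\in\mathcal M}\|u-v'\|_{L^2(B_2(y))},$$
and let $v_y$ be a minimizer. Then
$$|u(x)-v_y(x)|\le C\,d_u^*(y)\,\langle x-y\rangle^5 .\tag{11}$$
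To see this, divide the segment from $y$ to $x$ into at most $\langle x-y\rangle$ steps of length at most one, with vertices $y_j$. Consecutive approximants $v_{y_j}$ and $v_{y_{j+1}}$ differ by at most $2d_u^*(y)\langle x-y\rangle^2$ in $L^2(B_1(y_j))$. By (3), translated to $y_j$, they differ at $x$ by at most $Cd_u^*(y)\langle x-y\rangle^4$. Sum over $j$ and use $|u(x)-v_x(x)|\le Cd_u(x)$.

For $M>\|v\|_\infty$, let $\mathcal B_M=\{u\in\mathcal F_0:\|u\|_\infty<M\}$. For periodic $u$, let
$$\mathcal D(u)=\operatorname{Av}(d_u^*)^2 .$$

**Proposition 8.** *Every periodic $u\in\mathcal B_M$ satisfies*
$$E_0(u)-E_0(v)\ge c_M\,\mathcal D(u),$$
*where $c_M>0$ does not depend on the period lattice.*

*Proof.* By Lemma 5, it suffices to prove $d_u^*\le C_M\omega_u^*$ pointwise for all $u\in\mathcal B_M$.

Suppose instead that $d_{u_j}^*(y_j)>j\,\omega_{u_j}^*(y_j)$. Choose $x_j$ with
$$\langle x_j-y_j\rangle^{-2}d_{u_j}(x_j)\ge\tfrac12d_{u_j}^*(y_j),$$
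and translate so that $x_j=0$. Put $\epsilon_j=d_{u_j}(0)>0$. By (7),
$$d_{u_j}^*(0)\le2\epsilon_j,\qquad\omega_{u_j}^*(0)\le2\epsilon_j/j .$$
The numbers $\epsilon_j$ are bounded. So a subsequence of $u_j$ converges locally uniformly to some $u\in\mathcal F_0$ with $\omega_u=0$. By Proposition 6, $u\in\mathcal M$, and hence $\epsilon_j\to0$.

Let $v_j\in\mathcal M$ be a best approximant to $u_j$ at $0$, and put $w_j=(u_j-v_j)/\epsilon_j$. In $L^2(B_2)$, the function $w_j$ has norm one and is real-orthogonal to $\mathfrak gv_j$. By (11), the sequence is bounded in $\mathcal F_5$. Pass to limits $v_j\to v_\infty\in\mathcal M$ and $w_j\to w$. Since
$$K*\big(2\operatorname{Re}(\bar v_jw_j)+\epsilon_j|w_j|^2\big)=\omega_{u_j}/\epsilon_j\to0$$
pointwise, we get $K*\operatorname{Re}(\bar v_\infty w)=0$.

Proposition 7(a), transported by $G$, gives $w\in\mathfrak gv_\infty$. But $w$ has norm one and is orthogonal to that space, a contradiction. ∎

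## 5. Perturbations have no linear term

A perturbation of the energy density is, pointwise, linear in $d_u^*$, whereas Proposition 8 controls only the square. We show that the linear part cancels on average, even when the orientation of the lattice drifts and defects are present.

Call a $C^2$ map $r:\mathcal B_M\to C_b(\mathbb R^2;\mathbb R)$ *admissible with constant $C_0$* if it satisfies the following three conditions.

1. $r(gu)(g\cdot x)=r(u)(x)$ for all $g\in G$.
2. For $u\in\mathcal B_M$, $w\in\mathcal F_0$ and $N\in\{5,8\}$,
$$\|r(u)\|_\infty\le C_0,\qquad\|r'(u)w\|_{(N)}\le C_0\|w\|_{(N)},\qquad\|r''(u)(w,w)\|_{(10)}\le C_0\|w\|_{(5)}^2 .$$
3. $\frac d{dt}\operatorname{Av}r(tv)=0$ at $t=1$.

**Proposition 9.** *If $r$ is admissible, then every periodic $u\in\mathcal B_M$ satisfies*
$$|\operatorname{Av}r(u)-\operatorname{Av}r(v)|\le C\,\mathcal D(u),$$
*where $C$ depends only on $M$ and $C_0$.*

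*Proof.* Subtracting a constant, assume $\operatorname{Av}r(v)=0$. The case $u=0$ is trivial because $\mathcal D(0)>0$. Let $\Gamma$ be a period lattice of $u\ne0$, with cell $Q$. Write $d^*=d_u^*$ and $I=\int_Q(d^*)^2$. We must show that $\int_Qr(u)=O(I)$.

*Step 1: the energy attached to a zero.* Fix a smooth radial $\chi\ge0$, supported in $B_1$ and positive on $\overline{B}_{3/4}$. The covering radius of $\Lambda$ is $a/\sqrt3<3/4$. For a zero $p$ of $u$, put
$$\chi_p(x)=\frac{\chi(x-p)}{\sum_{u(p')=0}\chi(x-p')},\qquad F(u,p)=\int\chi_p\,r(u),$$
with $\chi_p=0$ where the denominator vanishes. Then $F(gu,g\cdot p)=F(u,p)$.

Suppose $v+w\in\mathcal B_M$ and $\|w\|_{(5)}$ is small. By Rouché's theorem, $v+w$ has one simple zero near each point of $\Lambda\cap B_3$ and no other zeros in $B_3$. These zeros depend smoothly on $w$, with derivatives controlled by the supremum norm on $B_4$.

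Write $F(v+w)$ for the value of $F$ at the zero near the origin. Since $F(tv)=\operatorname{Av}r(tv)$, we have $F(v)=0$ and $F'(v)v=0$. Condition 2 and Taylor's formula give
$$|F(v+w)-F'(v)w|\le C\|w\|_{(5)}^2,\qquad|F'(v)w|\le C\|w\|_{(8)} .\tag{12}$$

For $X\in\mathfrak g$ and small $\epsilon$, we have $F(e^{\epsilon X}v)=0$. By (2) and (12), the bounded functions $(e^{\epsilon X}v-v)/\epsilon$ converge to $Xv$ in $\|\cdot\|_{(8)}$, and $F'(v)$ applied to them tends to zero. Therefore
$$|F'(v)w|\le C\inf_{w_0\in\mathcal V}\|w-w_0\|_{(8)}\qquad(w\in\mathcal F_0).\tag{13}$$

*Step 2: good zeros.* Fix a small absolute constant $\epsilon_0$. Call a zero $p$ of $u$ *good* if $d^*(p)\le\epsilon_0$. By (11) and Rouché's theorem, a good zero lies within $C\epsilon_0$ of a zero $p^\circ$ of $v_p$, and no other zero of $u$ lies within distance one of it.

From now on, sums over zeros are taken modulo $\Gamma$. The discs $B_{1/2}(p)$ about good zeros are disjoint, so (7) gives
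$$\sum_{p\text{ good}}d^*(p)^2\le CI .\tag{14}$$

If $d^*(x)\le\epsilon_0/4$, then $u$ has a zero in $B_{3/4}(x)$, and all zeros in $B_1(x)$ are good. At such a point the weights $\chi_p(x)$ of the good zeros in the plane add up to one. The remaining points of $Q$ have measure $O(I)$. Hence
$$\int_Qr(u)=\sum_{p\text{ good}}F(u,p)+O(I).\tag{15}$$

*Step 3: the total deviation in moving frames.* The maps $\bar\xi_\lambda T_\lambda$, for $\lambda\in\Gamma$, form a subgroup $\widehat\Gamma\subset G$ that fixes $u$. Choose the approximants $v_p$ equivariantly under $\widehat\Gamma$.

A *frame* at a good zero $p$ is an element $g\in G$ with $gv=v_p$ and $g\cdot0=p^\circ$. There are six frames at $p$, of the form $g\gamma_*^j$. Put
$$w_g=g^{-1}u-v,\qquad W=\frac16\sum_gw_g,$$
where the finite sum runs over all frames modulo $\widehat\Gamma$. Since $w_{g\gamma_*}=\gamma_*^{-1}w_g$, we have $\gamma_*W=W$.

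By (11), $\|w_g\|_{(5)}\le Cd^*(p)$. Also $F(u,p)=F(v+w_g)$. So (12), (14) and (15) give
$$\int_Qr(u)=F'(v)W+O(I).\tag{16}$$

*Step 4: $W$ is almost translation invariant modulo $\mathcal T$.* Let $g$ be a frame at a zero $p$ with $d^*(p)\le\epsilon_0/9$. There is a zero $p'$ of $u$ close to $g\gamma_a^{-1}\cdot0$. Since $|p'-p|\le2$, (7) gives $d^*(p')\le9d^*(p)$, so $p'$ is good.

By (11), $v_p$ and $v_{p'}$ differ by $O(d^*(p))$ on $B_2(p')$. By (3),
$$\gamma_ag^{-1}v_{p'}=e^Xv$$
for a unique small $X$, and $|X|\le Cd^*(p)$. Thus $g'=g\gamma_a^{-1}e^X$ is a frame at $p'$. By (2),
$$w_{g'}=e^{-X}(v+\gamma_aw_g)-v=\gamma_aw_g-Xv+O\big(d^*(p)^2\big)\quad\text{in }\|\cdot\|_{(7)} .\tag{17}$$

The map $g\mapsto g'$ commutes with $\widehat\Gamma$ and is injective. Indeed, if $g_1'=g_2'$, then $g_1^{-1}g_2$ is within $C\epsilon_0$ of the identity. The two frames are then based at the same zero, so they differ by a power of $\gamma_*$, which must be trivial.

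By (14), the map is undefined on only $O(I)$ classes of frames. Since the set of classes is finite, its image misses the same number. Each omitted $w_g$ is bounded in $\|\cdot\|_{(5)}$. Summing (17) therefore gives
$$\|\gamma_aW-W-t\|_{(7)}\le CI\quad\text{for some }t\in\mathcal T .$$

Proposition 7(c) and (13) now give $|F'(v)W|\le CI$. With (16), this proves the proposition. ∎

## 6. The full functional

### 6.1 Eliminating the higher Landau levels

By Mehler's formula, the kernel of $e^{-tL}$ is
$$\frac{e^{i\pi y\wedge x}}{1-e^{-4\pi t}}\exp\Big(-\frac\pi2\coth(2\pi t)|x-y|^2\Big).$$
Put $\mathcal R=\int_0^\infty(e^{-tL}-\Pi)\,dt$. Its kernel is Hermitian, and is bounded in modulus by a function of $x-y$ that is integrable against every polynomial.

Thus $\Pi$ and $\mathcal R$ are bounded in each norm $\|\cdot\|_{(N)}$, commute with $G$, and are symmetric on every magnetic torus. On tempered distributions,
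$$L\mathcal R=\mathcal RL=1-\Pi,\qquad\Pi\mathcal R=0 .$$
Also $\|\Pi\varphi\|_\infty\le2\|\varphi\|_\infty$.

Write $\psi=\sqrt\delta\,U$ and $\mu=2\pi+\delta\theta$, with $\delta>0$ small and $|\theta-\beta|\le1$. Equation (1) becomes
$$LU=\delta\mathcal N(U),\qquad\mathcal N(U)=(\theta-|U|^2)U .\tag{18}$$
By Input B, its bounded solutions satisfy $\|U\|_\infty\le M_0$ for an absolute constant $M_0$. Fix $M=2M_0+\|v\|_\infty+1$.

For small $|\delta|$ and $u\in\mathcal B_M$, the contraction principle gives a unique $\mathcal U(u)\in C_b$ with $\|\mathcal U(u)\|_\infty\le M+1$ such that
$$\mathcal U(u)=u+\delta q(u),\qquad q(u)=\mathcal R\,\mathcal N(\mathcal U(u)).$$
It is real-analytic in $(u,\delta,\theta)$. By uniqueness, $\mathcal U$ commutes with $G$. Applying $\mathcal R$ to (18) shows that
$$U=\mathcal U(\Pi U)\quad\text{for every bounded solution of (18).}\tag{19}$$

The derivatives in $u$ are
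$$\mathcal U'w=(1-\delta\mathcal R\mathcal N')^{-1}w,\qquad\mathcal U''(w,w)=\delta(1-\delta\mathcal R\mathcal N')^{-1}\mathcal R\,\mathcal N''(\mathcal U'w,\mathcal U'w).$$
For small $\delta$, the Neumann series converges in $\|\cdot\|_{(N)}$ for all $N\le10$. Hence $\mathcal U$ and $q$ satisfy the bounds of condition 2 in §5, uniformly in $\delta$. In particular,
$$\|\mathcal U(u_1)-\mathcal U(u_2)\|_{(5)}\le2\|u_1-u_2\|_{(5)} .\tag{20}$$
By covariance, the same holds with the weight centered at any point.

### 6.2 The Abrikosov solution

Let $U=\mathcal U(v)$. The function $\Pi\mathcal N(U)$ is $S$-invariant, so it equals $\alpha v$, where
$$\alpha=\operatorname{Av}\bar v\,\mathcal N(U)=\operatorname{Av}\bar U\mathcal N(U)-\delta\operatorname{Av}\overline{\mathcal R\mathcal N(U)}\,\mathcal N(U)\in\mathbb R .$$
At $\delta=0$ we have $\alpha=\theta-\beta$. The implicit function theorem gives an analytic function $\theta(\delta)=\beta+O(\delta)$ for which $\alpha=0$. We fix this choice of $\theta$ from now on.

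Then $U$ solves (18), and $\mu=2\pi+\delta\theta(\delta)$ increases with $\delta$. Define
$$\psi_\mu=\sqrt\delta\,\mathcal U(v).$$
This solution is $S$-invariant, so it vanishes on $\Lambda$. By elliptic estimates, $\mathcal U(v)\to v$ in $C^1_{\rm loc}$ as $\delta\to0$. So for small $\delta$ there are no other zeros, and each zero is nondegenerate of degree one.

The density $n(\mu)=\delta+O(\delta^2)$ is analytic in $\delta$, hence strictly increasing for small $\delta$. Testing (1) with $\psi_\mu$ gives $e_\triangle(\mu)=-\frac12\operatorname{Av}|\psi_\mu|^4$.

### 6.3 Proof of Theorem 1

Let $u\in\mathcal B_M$ be periodic, and write $U=\mathcal U(u)$ and $q=q(u)$. Then $LU=\delta(1-\Pi)\mathcal N(U)$ and $(1-\Pi)U=\delta q$. Hence $\operatorname{Av}\bar ULU=\delta^2\operatorname{Av}\bar q\,\mathcal N(U)$. It follows that
$$\delta^{-2}\operatorname{Av}e_\mu\big(\sqrt\delta\,\mathcal U(u)\big)=E_0(u)+\delta\operatorname{Av}r_\delta(u),\tag{21}$$
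where
$$r_\delta(u)=\operatorname{Re}\big(\bar q\,\mathcal N(U)\big)-2\int_0^1\operatorname{Re}\big(\bar q\,\mathcal N(u+t\delta q)\big)dt-\frac{\theta-\beta}\delta|u|^2 .$$

The density $r_\delta$ satisfies conditions 1 and 2 of §5, with a constant independent of $\delta$. To check condition 3, put $u=tv$ in (21). The left side is stationary at $t=1$ because $\psi_\mu$ solves (1). So is $E_0(tv)=\beta(t^4/2-t^2)$. Thus $r_\delta$ is admissible.

Propositions 8 and 9 now give, for every periodic $u\in\mathcal B_M$,
$$\operatorname{Av}e_\mu\big(\sqrt\delta\,\mathcal U(u)\big)-e_\triangle(\mu)\ge\delta^2(c_M-C\delta)\,\mathcal D(u)\ge\tfrac12c_M\delta^2\,\mathcal D(u),\tag{22}$$
provided $\delta$ is below an absolute constant. This defines $\mu_0$.

Fix a period lattice and its phases. On that torus the energy has a minimizer, which is a smooth bounded solution of (1). By (19), it has the form $\sqrt\delta\,\mathcal U(u)$ with $u\in\mathcal B_M$ periodic. So (22) proves the lower bound.

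A state attaining the bound is itself a minimizer, and (22) forces $\mathcal D(u)=0$. Then $u$ agrees with some $gv$ on a disc, hence everywhere. The state is therefore $g\psi_\mu$. The converse is clear. ∎

### 6.4 Proof of Theorem 2

Both integrands are bounded, so up to an error $O(R)$ we may assume that $R$ is an even integer. Put $U=\psi/\sqrt\delta$ and
$$u=\Pi U,\qquad u_R=\Pi\sum_{\lambda\in R\mathbb Z^2}T_\lambda(1_{Q_R}U).$$
Both functions lie in $\mathcal B_M$, and $u_R$ is periodic.

For $y\in Q_R$, let $\epsilon(y)=(1+\operatorname{dist}(y,\partial Q_R))^{-5}$. Then $\int_{Q_R}\epsilon=O(R)$. The Gaussian decay of the kernel of $\Pi$ gives
$$|u(x)-u_R(x)|\le C\epsilon(y)\langle x-y\rangle^5 .$$
By (19) and (20), the same bound holds for $U-\mathcal U(u_R)$. It then holds for
$$L\big(U-\mathcal U(u_R)\big)=\delta(1-\Pi)\big(\mathcal N(U)-\mathcal N(\mathcal U(u_R))\big).$$
Interior elliptic estimates give $|D(U-\mathcal U(u_R))(y)|\le C\epsilon(y)$. So the energies of $\psi$ and $\sqrt\delta\,\mathcal U(u_R)$ in $Q_R$ differ by $O(R)$.

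By (11) and (20),
$$\operatorname{dist}_\mu(\psi;y)\le C\big(\epsilon(y)+d^*_{u_R}(y)\big).$$
Applying (22) to $u_R$ proves the first assertion.

For the second, compare $\psi$ with $\chi\psi_\mu+(1-\chi)\psi$. Here $\chi$ is a cutoff supported in $Q_R$, with bounded gradient, equal to one at distance more than one from the boundary. Minimality gives $\int_{Q_R}(e_\mu(\psi)-e_\triangle(\mu))\le CR$, and the first assertion applies. ∎

## 7. Proof of Theorem 3

The minimizer solves
$$-D^2\Psi_\ell+V(x/\ell)\Psi_\ell+|\Psi_\ell|^2\Psi_\ell=\mu_\ell\Psi_\ell .$$
Kato's inequality and the maximum principle give $|\Psi_\ell|^2\le\mu_\ell$.

*The multiplier.* Testing the equation with $\Psi_\ell$ and using $L\ge0$ gives
$$0\le(\mu_\ell-2\pi)m\ell^2\le2\big(\mathcal E_\ell[\Psi_\ell]-2\pi m\ell^2\big).$$
Take a real $\zeta\in C_c^\infty$ with $\int\zeta^2=1$, and use $(\sqrt m+o(1))\zeta(x/\ell)v(x)$ as a trial state. Since $Lv=0$, its kinetic energy is $2\pi m\ell^2+O(1)$. Hence
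$$\limsup_{\ell\to\infty}\mu_\ell\le2\pi+2\int V\zeta^2+\beta m\int\zeta^4 .$$
This proves boundedness. Choosing $\zeta$ supported near a zero of $V$, and then $m$ small, gives $\bar\mu<\mu_0$.

*Part (a).* By elliptic estimates, any subsequence of $T_{-x_\ell}\Psi_\ell$ has a further subsequence converging in $C^1_{\rm loc}$. The limit $\psi$ is a bounded solution of (1) with chemical potential $\mu(X)$. If $\mu(X)\le2\pi$, then $\psi=0$ by Input B.

We claim that $\psi$ minimizes the energy under compactly supported perturbations. Let $\mathcal J=\mathcal E_\ell-\mu_\ell\|\cdot\|_{L^2}^2$. Given $\varphi\in C_c^\infty$, put $Y=\Psi_\ell+T_{x_\ell}\varphi$. Then $tY$ has the prescribed mass for some $t$ with $t^2=1+O(\ell^{-2})$, and
$$\mathcal J[tY]-\mathcal J[Y]=(t^2-1)\Big(\mathcal J[Y]+\tfrac12\int|Y|^4\Big)+\tfrac12(t^2-1)^2\int|Y|^4 .$$
The expression in large parentheses vanishes for $Y=\Psi_\ell$, so for our $Y$ it is $O(1)$. Also $\int|Y|^4=O(\ell^2)$. Hence
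$$\mathcal J[Y]\ge\mathcal J[\Psi_\ell]-O(\ell^{-2}),$$
and the claim follows by passing to the limit.

Now apply Theorem 2. Since $\operatorname{dist}_\mu$ is continuous under bounded, locally uniform convergence, this proves (a).

*Part (b).* For $j=1,2$ put
$$f_\ell(X)=\Big|\big(K*|\Psi_\ell|^{2j}\big)(\ell X)-\operatorname{Av}|\psi_{\mu(X)}|^{2j}\Big| .$$
These functions are uniformly bounded. Recall that $K*|g\psi_\mu|^{2j}=\operatorname{Av}|\psi_\mu|^{2j}$, which is continuous in $\mu$. By (a) and the Cauchy–Schwarz inequality, the mean of $f_\ell$ over $X+\ell^{-1}Q_R$ has upper limit at most $C(X)R^{-1/2}$, for every $X$.

Integrate over $X$ in a ball, let $\ell\to\infty$, and then let $R\to\infty$. Fatou's lemma and dominated convergence give $f_\ell\to0$ in $L^1_{\rm loc}$. Since $\int K=1$, it follows that
$$|\Psi_\ell(\ell X)|^{2j}\rightharpoonup\operatorname{Av}|\psi_{\mu(X)}|^{2j}.$$

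The integrals $\int V(X)|\Psi_\ell(\ell X)|^2dX$ are bounded, so no mass escapes to infinity, and the total integrals converge as well. For $j=1$ this gives $\int n(\bar\mu-V)=m$. That equation determines $\bar\mu$, because $n$ is strictly increasing on $[2\pi,\mu_0)$. For $j=2$, the identities
$$\mathcal E_\ell[\Psi_\ell]=\mu_\ell m\ell^2-\tfrac12\int|\Psi_\ell|^4,\qquad e_\triangle(\mu)=-\tfrac12\operatorname{Av}|\psi_\mu|^4$$
give the limit of the energy. ∎
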